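\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Void}[Theorem]{}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Ki}{K^{\mathrm{inv}}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
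\title{Hermitian $K$-theory of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berrick and Karoubi showed that the Hermitian $K$-theory of $\Z[1/2]$ is, $2$-adically, the homotopy fixed points of its algebraic $K$-theory. We prove the corresponding statement for Waldhausen's $K$-theory of a finite complex $X$. It holds whenever $X$ is simply connected, and so in particular for the sphere spectrum. More generally it holds when $\pi_1X$ has a finite classifying space and satisfies the Farrell--Jones conjectures. For an arbitrary finite complex, the obstruction depends only on the fundamental group and orientation character. For manifolds with fundamental groups as above, it follows that surgery theory is at the prime $2$ the Tate construction on pseudoisotopy theory.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

In \cite{WW2}, \cite{WW3}, Weiss and Williams attached to a space $X$ with a stable spherical fibration $\xi$ a homotopy cartesian square of spectra
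\begin{equation}\label{square}
\begin{array}{ccc}
\GW(X,\xi)&\longrightarrow&L^v(X,\xi)\\
\downarrow&&\ \ \downarrow^{\Xi}\\
A(X,\xi)^{hC_2}&\longrightarrow&A(X,\xi)^{tC_2}.
\end{array}
\end{equation}
In it $A(X,\xi)$ is Waldhausen's $K$-theory of $X$, on which the group $C_2$ of order two acts by Spanier--Whitehead duality twisted by $\xi$. The superscripts denote homotopy fixed points and the Tate construction, and $L^v$ is visible $L$-theory. The upper left corner, which they call $LA$ and define as the pull-back, has since been identified with the Hermitian $K$-theory of spectra parametrized by $X$ \cite{C2}.

A ring with involution gives a square of the same shape, and Thomason's homotopy limit problem \cite{Th} asks whether its vertical maps are $2$-adic equivalences. Berrick and Karoubi proved this for $\Z[1/2]$ \cite[Theorem C]{BK}. Williams conjectured it in general, with a view to geometric topology \cite{Wil}. Some finiteness is needed \cite[Appendix C]{BKO}, but the statement is now known for fields and schemes over $\Z[1/2]$ of finite virtual cohomological dimension \cite{HKO}, \cite{BKSO}, and for rings of integers in number fields \cite{C3}.

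These theorems concern discrete rings. Automorphisms of manifolds, however, are governed by (\ref{square}) itself, which belongs to the ring spectrum $\Sph[\Omega X]$. Here we solve the homotopy limit problem for (\ref{square}), for all simply connected finite complexes and for a large class of other fundamental groups (Section \ref{main}).

\medskip

\textit{Related work.} The case of a point has long been expected; we recall its being attributed to J.~Rognes and M.~Weiss, and know of no published proof. The closest results concern real topological cyclic homology. H{\o}genhaven \cite{Hog} and Dotto, Moi and Patchkoria \cite{DMP} computed it, and its geometric fixed points, for spherical group rings. Harpaz, Nikolaus and Shah have announced a real cyclotomic trace which identifies these geometric fixed points with normal $L$-theory (see \cite{DMP}, \cite{QS}). That announcement suggested the form of Theorem B below. We do not use it: our statements concern Tate spectra, and our proofs need only the ordinary cyclotomic trace with its involution.

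\section{Geometric background}\label{background}

Let $M$ be a closed connected topological manifold of dimension $m\geq5$. Its structure space $\mathcal S(M)$ parametrizes the manifolds homotopy equivalent to $M$. The basepoint component measures the difference between homotopy automorphisms and homeomorphisms of $M$. This space is traditionally studied in two steps, each controlled by the cofiber of an assembly map.

Surgery theory describes the block version $\widetilde{\mathcal S}(M)$ by means of the cofiber $\Str(M)$ of assembly in quadratic $L$-theory \cite{Ran}. Pseudoisotopy theory accounts for the passage from $\widetilde{\mathcal S}(M)$ to $\mathcal S(M)$. It is controlled by the cofiber $\Wh(M)$ of assembly in $A$-theory, the topological Whitehead spectrum. The main theorem of \cite{WW3} joins the two steps. It gives a map from $\mathcal S(M)$ to $\Omega^{\infty+1}$ of the homotopy pull-back of
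\begin{equation}\label{WW}
\Wh(M,\nu_M)^{hC_2}\longrightarrow\Wh(M,\nu_M)^{tC_2}\overset{\Xi}{\longleftarrow}\Str(M,\nu_M),
\end{equation}
where $\nu_M$ is the normal fibration, of rank $-m$. This map is an isomorphism on $\pi_k$ for $0<k<c(M)$. The number $c(M)$ comes from the concordance stable range, and is roughly $m/3$ when $M$ is smoothable.

Surgery thus appears as an ingredient separate from $A$-theory. We shall see that, for the fundamental groups in question, the right-hand arrow of (\ref{WW}) is a $2$-adic equivalence. At the prime $2$, the involution on $\Wh(M)$ already determines the surgery classification.

\section{Main results}\label{main}

All constructions are homotopy invariant, and group actions on spectra are taken in the Borel sense. We write $Y^t$ for $Y^{tC_2}$. A $2$-adic equivalence is a map that becomes an equivalence modulo $2$.

We use the Poincar\'e $\infty$-categories of \cite{C1}, \cite{C2}. The category of compact parametrized spectra over $X$ carries the visible Poincar\'e structure determined by $\xi$ \cite[\S4.4]{C1}. Its $K$-, $\GW$- and $L$-spectra are those of (\ref{square}) \cite[\S4.6]{C2}. The quadratic structure with the same duality gives $L^q(X,\xi)$, and \emph{normal $L$-theory} is defined by the cofiber sequence
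\[
L^q(X,\xi)\longrightarrow L^v(X,\xi)\longrightarrow L^n(X,\xi).
\]
Suspending $\xi$ suspends the map $\Xi$, since its source and target are bordism invariant \cite[\S3.5]{C2}. In proofs we may therefore take $\xi$ to have rank zero, and we do so unless otherwise stated.

A functor $F$ of pairs $(X,\xi)$, with $X$ a finite complex, has an assembly map
\[
\colim_{x\in X}F(x,\xi_x)\longrightarrow F(X,\xi).
\]
We call $F$ \emph{excisive} if this is always an equivalence. The colimit is finite, and so commutes with the Tate construction. The cofibers of assembly for $A$ and $L^q$ are $\Wh(X,\xi)$ and $\Str(X,\xi)$.

Call a group $\pi$ with a character $w:\pi\to\{\pm1\}$ \emph{admissible} if $B\pi$ is homotopy equivalent to a finite complex, and the assembly maps
\[
H_i(B\pi;K(\Z))\to K_i(\Z\pi),\qquad H_i(B\pi;L^q(\Z)^w)\to L^q_i(\Z\pi,w)
\]
are isomorphisms for all integers $i$. All decorations of the $L$-groups then agree. The trivial group is admissible. So is every group with finite classifying space that satisfies the Farrell--Jones conjectures with coefficients. Examples are torsion-free hyperbolic groups and fundamental groups of closed nonpositively curved manifolds \cite{BLR}, \cite{BL}, \cite{Weg}.

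\medskip
\noindent\textbf{Theorem A.} \emph{Let $X$ be a connected finite complex and $\xi$ a stable spherical fibration on $X$, of any rank. If $(\pi_1X,w_1\xi)$ is admissible, then
\[
\GW(X,\xi)\longrightarrow A(X,\xi)^{hC_2}\quad\text{and}\quad
\Xi:L^v(X,\xi)\longrightarrow A(X,\xi)^{tC_2}
\]
are $2$-adic equivalences.}
\medskip

Much of this is independent of the fundamental group. Let $\TC$ denote $2$-completed topological cyclic homology, and $\Ki$ the fiber of the cyclotomic trace $K^\wedge_2\to\TC$. Both carry involutions (Appendix A).

\medskip
\noindent\textbf{Theorem B.} \emph{For every finite complex $X$ and every $\xi$ of rank zero there is a natural map of cofiber sequences
\[
\begin{array}{ccccc}
L^q(X,\xi)&\longrightarrow&L^v(X,\xi)&\longrightarrow&L^n(X,\xi)\\
\ \downarrow^{\lambda}&&\ \downarrow^{\Xi}&&\ \downarrow^{\nu}\\
\Ki(X,\xi)^t&\longrightarrow&A(X,\xi)^t&\longrightarrow&\TC(X,\xi)^t
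\end{array}
\]
in which $\nu$ is a $2$-adic equivalence. For connected $X$, the cofiber of $\Xi$ modulo $2$ depends only on $(\pi_1X,w_1\xi)$.}
\medskip

The consequences for manifolds are as follows.

\medskip
\noindent\textbf{Theorem C.} \emph{Under the hypotheses of Theorem A, the map $\Xi$ induces isomorphisms
\[
\pi_i\Str(X,\xi)\otimes\Z_2\cong\pi_i\big(\Wh(X,\xi)^{tC_2}\big)\qquad(i\in\Z).
\]
Let $M$ be a closed connected manifold of dimension at least $5$, with $(\pi_1M,w_1M)$ admissible. Then:}
\begin{enumerate}
\item[(a)] \emph{the homomorphism from the structure group $\pi_0\widetilde{\mathcal S}(M)$ to the group $\pi_1(\Wh(M,\nu_M)^{tC_2})$ has kernel the odd torsion subgroup;}
\item[(b)] \emph{$\pi_k\widetilde{\mathcal S}(M)\otimes\Z_2\cong\pi_{k+1}(\Wh(M,\nu_M)^{tC_2})$ for all $k\geq1$;}
\item[(c)] \emph{$\pi_k(\mathcal S(M);\Z/2^j)\cong\pi_{k+1}(\Wh(M,\nu_M)^{hC_2};\Z/2^j)$ for $j\geq 1$ and $2\leq k<c(M)$.}
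\end{enumerate}
\medskip

We shall quote the following results. A ring spectrum stands for its category of perfect modules, with a duality that preserves free modules.

\begin{enumerate}
\item[(F1)] If $R$ is connective, then $L^q(R)\simeq L^q(\pi_0R)$ \cite[\S1.2]{C3}, and $L^q(R)_{(2)}$ is a generalized Eilenberg--Mac Lane spectrum \cite{TW}. If $R$ is discrete and $2$-adically complete, then $L^q(R)\simeq L^q(R/2)$ \cite{Wall}.
\item[(F2)] If $R$ is connective, then $\Ki(R)\simeq\Ki(\pi_0R)$ \cite{DGM}. For a finite field $k$ of characteristic $2$, with Witt ring $W(k)=\pi_0\TR(k)$, one has $\Ki(W(k))\simeq\Ki(k)$. The only nonzero homotopy group of this spectrum is $\pi_{-2}=W(k)/(1-F)\cong\Z_2$ \cite{HM}, \cite{CMM}.
\item[(F3)] The functor $L^n$ is excisive, and $L^n(*)\simeq\Sph\vee\RP^\infty_{-1}$, where $\RP^\infty_{-1}$ is the Thom spectrum of minus the Hopf line bundle. See \cite[Chapters 3, 4 and 8]{WW3}, where $L^n$ is called visible hyperquadratic $L$-theory.
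\item[(F4)] The map $\Xi:L^q(R)\to K(R)^t$ is a $2$-adic equivalence for $R=\Z[1/2]$ \cite{BK} and for $R=\Q_2$ \cite{HKO}. For this formulation see \cite[\S2]{BKSO}.
\end{enumerate}

\smallskip

\textit{Plan of the proofs.} The Tate construction does not commute with infinite colimits, so the usual connectivity arguments of trace theory are not available. Their replacement, in Section \ref{methods}, is a form of Smith theory for the reflections of the free loop space. It shows that $\TC^t$ is excisive on finite complexes, although $\TC$ is not.

In Section \ref{separation} we find that $\TC^t$ is built from finitely many suspension spectra. It therefore receives no maps from quadratic $L$-theory, and this defines $\lambda$ and $\nu$.

Section \ref{checks} treats a point. The map $\lambda$ is computed from (F4) and a transfer from $\F_4$. For $\nu$, the Steenrod algebra reduces the question to one class in degree $-1$, which is detected by the Arf invariant. Theorems A and B are deduced in Section \ref{proofs}, and Theorem C in Section \ref{computations}.

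\section{Vanishing methods}\label{methods}

If a spectrum $Y$ with $C_2$-action is bounded below, then $Y^t$ is $2$-complete and is unchanged by $2$-completing $Y$ \cite[Lemma I.2.9]{NS}. Moreover $(-)^t$ commutes with limits of towers that are uniformly bounded below. Indeed, homotopy fixed points commute with all limits, and homotopy orbits commute with these because $BC_2$ has finite skeleta.

Write $\T\subset O(2)$ for the circle group, $\mu_k\subset\T$ for its subgroup of order $k$, and $r\in O(2)$ for complex conjugation. Put $V=\mu_2\times\langle r\rangle$. If $O(2)$ acts on $E$, then $r$ acts on $E_{h\T}$ and on $E_{h\mu_k}$. A \emph{cyclotomic spectrum with involution} is such an $E$ together with a map $\varphi:E\to E^{t\mu_2}$, equivariant for $O(2)\cong O(2)/\mu_2$. Then $r$ also acts on
\begin{equation}\label{TC}
\TC(E)=\fib\big(\can-\varphi:E^{h\T}\longrightarrow(E^{t\mu_2})^{h\T}\big)^\wedge_2 .
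\end{equation}

\begin{Proposition}\label{criterion}
Let $E$ and $Z$ be bounded below spectra with $O(2)$-action. Suppose that $Z$ has finitely generated homotopy groups, and that
\[
(H\F_2\wedge E_{h\mu_2})^t=0 .
\]
\emph{(a)} For all $n\geq0$ we have $((Z\wedge E)_{h\mu_{2^n}})^t=0$.

\noindent\emph{(b)} If $Z\wedge E$ underlies a cyclotomic spectrum with involution $E'$, then $\TC(E')^t=0$.
\end{Proposition}

\begin{proof}
(a) Let $\rho_k$ be the representation of $O(2)$ on $\mathbb C$ in which $z\in\T$ acts by $z^k$ and $r$ by conjugation. Its unit circle is $O(2)/\langle\mu_k,r\rangle$, so that $(S(\rho_k)_+\wedge E)_{h\T}\simeq E_{h\mu_k}$ equivariantly.

The mod $2$ Euler class of $\rho_2$ restricts to zero on $V$. It is therefore zero, because $H^*(BO(2);\F_2)\to H^*(BV;\F_2)$ is injective. By the Gysin sequence, $H\F_2$ is an $O(2)$-equivariant retract of $H\F_2\wedge S(\rho_2)_+$. Hence the exact functor
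\[
\Phi(Y)=((Y\wedge E)_{h\T})^t
\]
vanishes on $H\F_2$.

A finite abelian $2$-group with an action of $\pi_0O(2)$ has composition factors $\F_2$. So $\Phi$ vanishes on each Postnikov truncation of $Z/2$. Passing to the limit gives $\Phi(Z/2)=0$, and then $\Phi(Z)=0$ by $2$-completeness. Now replace $Z$ by $Z\wedge S(\rho_{2^n})_+$.

(b) We use the classical description of $\TC$, in the form of \cite[\S II.4]{NS}. Put $P_n=(E')^{h\mu_{2^n}}$ and $Q_n=((E')^{t\mu_2})^{h\mu_{2^n}}$, and let $\TR$ be the fiber of
\[
\prod_{n\geq0}P_n\longrightarrow\prod_{n\geq0}Q_n,\qquad(x_n)\longmapsto(\can\,x_{n+1}-\varphi x_n).
\]
Restriction to subgroups gives a self-map $F$ of each product, and hence of $\TR$. The fibers of $1-F$ on the products are $\lim P_n$ and $\lim Q_n$, which are $2$-adically the two terms of (\ref{TC}). Thus $\TC(E')$ is the $2$-completed fiber of $1-F$ on $\TR$.

Truncating the products exhibits $\TR$ as the limit of a tower. Its layers are $E'$ and the fibers of $\can:P_n\to Q_{n-1}$. By \cite[Lemma II.4.1]{NS}, the norm identifies the latter with $E'_{h\mu_{2^n}}$. All these maps commute with $r$. The tower is uniformly bounded below, so (a) gives $\TR^t=0$, and the assertion follows.
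\end{proof}

We verify the hypothesis for the free loop space $LX$, on which $O(2)$ acts through the circle. The usual localization theorem does not apply directly, since $LX$ is infinite-dimensional.

\begin{Proposition}\label{loops}
Let $X$ be a finite complex, embedded in $LX$ as the constant loops. Then $Y=H\F_2\wedge LX/X$ satisfies $(Y_{h\mu_2})^t=0$.
\end{Proposition}

\begin{proof}
Let $H$ be one of the groups $\langle r\rangle$, $\langle-r\rangle$, $V$. Let $\Theta$ be an exact functor on $H\F_2$-modules with $H$-action that vanishes on all modules induced from proper subgroups. We apply $\Theta$ to $H$-spaces by taking chains. We claim that $\Theta(Y)=0$.

First observe the following. Let $B\subseteq B'$ be finite $H$-CW complexes with the same $H$-fixed points, and let $N\to B'$ be an equivariant map which is a fibration. Then
\begin{equation}\label{smith}
\Theta(N|_B)\overset{\simeq}{\longrightarrow}\Theta(N).
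\end{equation}
This holds because the cells of $B'$ outside $B$ give a finite filtration of the relative chains, whose layers are induced from proper subgroups. No finiteness of the fiber is needed.

The action of $H$ on the circle has as fundamental domain an arc $J$, whose endpoints have stabilizers $H_0,H_1$ of order two. Evaluation at the endpoints is a fibration
\[
N=\mathrm{map}(H\times J,X)\longrightarrow B'=\mathrm{map}(H,X)\times\mathrm{map}(H,X).
\]
Its restriction to $B=\mathrm{map}(H/H_0,X)\times\mathrm{map}(H/H_1,X)$ is $LX$. We may take $X$ to be a finite simplicial complex. Then $B\subseteq B'$ are finite $H$-complexes, each with fixed point set $X\times X$. So $\Theta(LX)\simeq\Theta(N)$ by (\ref{smith}).

On the other hand, the composite $X\to LX\to N\simeq\mathrm{map}(H,X)$ is the diagonal. It is the inclusion of the fixed points of a finite $H$-complex, so $\Theta$ inverts it as well. This proves the claim.

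Let $a,b,c\in H^1(BV;\F_2)$ be the characters with kernels $\langle r\rangle$, $\langle-r\rangle$, $\mu_2$. The claim gives
\[
Y^{t\langle r\rangle}=Y^{t\langle-r\rangle}=0,\qquad Y^{hV}[(abc)^{-1}]=0,\qquad(Y^{t\mu_2})^t=0 .
\]
For the third functor, note that one of $a,b,c$ vanishes on any proper subgroup. For the fourth, a module induced from $\mu_2$ is killed by the outer Tate construction, and a module induced from any other proper subgroup by the inner one.

Now $(Y^{h\mu_2})^t=Y^{hV}[c^{-1}]$. The cofibers of multiplication by $a$ and $b$ on this spectrum are shifts of $Y^{t\langle r\rangle}$ and $Y^{t\langle-r\rangle}$. So $a$ and $b$ act invertibly, and the spectrum equals $Y^{hV}[(abc)^{-1}]=0$. Finally, apply $(-)^t$ to the norm sequence $Y_{h\mu_2}\to Y^{h\mu_2}\to Y^{t\mu_2}$.
\end{proof}

Next we remove the twisting. Let $\cC(X,\xi)$ be the full spectral subcategory of parametrized spectra on the objects $x_!\Sph$, for $x\in X$. It is the linearization $\Sph[X]$ of the $\infty$-groupoid $X$, and its perfect modules are the compact parametrized spectra. The dual of $x_!\Sph$ is $x_!\xi_x$. Since $\xi$ has rank zero, $\cC(X,\xi)$ is therefore a spectral category with duality.

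\begin{Lemma}\label{untwist}
There is a natural $O(2)$-equivariant equivalence
\[
H\F_2\wedge\THH(\cC(X,\xi))\simeq H\F_2\wedge LX_+,
\]
under which assembly is the inclusion of the constant loops.
\end{Lemma}

\begin{proof}
The left side is the cyclic bar construction, over $H\F_2$, of the $H\F_2$-linear category with duality $H\F_2\wedge\cC(X,\xi)$. Linearization is a left adjoint, and colimits of categories with duality are formed on underlying categories. So this category with duality is the colimit over $x\in X$ of the $H\F_2\wedge\cC(x,\xi_x)$.

Each of those is the unit $H\F_2$-linear category with some duality. The automorphism space of the unit category is $B\mathrm{GL}_1(\F_2)$, a point. Hence the space of unit categories with duality is contractible, and the diagram is constant, naturally in $(X,\xi)$. Its colimit is the linearization of the $\infty$-groupoid $X$, with the duality that reverses paths. The cyclic bar construction of the latter is $LX$ with its usual $O(2)$-action (compare \cite{Hog}).
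\end{proof}

\begin{Theorem}\label{excision}
For $R=\Sph$ and $R=H\Z$, the functor
\[
(X,\xi)\longmapsto\TC(R\wedge\cC(X,\xi))^t
\]
is excisive.
\end{Theorem}

\begin{proof}
Let $E$ be the cofiber of assembly for $\THH(\cC(X,\xi))$. By Lemma \ref{untwist} and Proposition \ref{loops}, it satisfies the hypothesis of Proposition \ref{criterion}. The cofiber $E'$ of assembly for $\THH(R\wedge\cC(X,\xi))$ is a cyclotomic spectrum with involution, with underlying $O(2)$-spectrum $\THH(R)\wedge E$. Since $\THH(R)$ has finitely generated homotopy groups, $\TC(E')^t=0$. The exact functor $\TC(-)^t$ commutes with the finite colimit over $X$, so $\TC(E')^t$ is the cofiber of the assembly map in question.
\end{proof}

\section{Separating the quadratic and normal parts}\label{separation}

We follow the involution through the calculation of $\TC(\Sph)$ by B\"okstedt, Hsiang and Madsen \cite{BHM}, as presented in \cite[\S IV.3]{NS}. Compare \cite{Hog}.

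\begin{Proposition}\label{TCS}
The spectrum $\TC(\Sph)^t$ has a finite filtration whose layers are the $2$-completions of $\Sph$, $\Sigma^{-1}\Sph$ and $\Sigma^\infty_+\RP^\infty$.
\end{Proposition}

\begin{proof}
We complete at $2$ throughout. The group $O(2)$ acts trivially on $\THH(\Sph)=\Sph$, and $\varphi$ is the canonical map $\Sph\to\Sph^{h\mu_2}\to\Sph^{t\mu_2}$. So in (\ref{TC}) we have $\varphi=\can\circ\psi$, where $\psi$ is the self-map of $\Sph^{h\T}$ induced by squaring on $\T$. This gives an equivariant cofiber sequence
\[
\fib(1-\psi)\longrightarrow\TC(\Sph)\longrightarrow\fib(\can).
\]

The spectrum $\Sph^{h\T}$ splits equivariantly into $\Sph$ and the dual of $\Sigma^\infty B\T$. On the first summand $\psi$ is the identity. The second is the limit of a tower with layers $\Sigma^{-2k}\Sph$, $k\geq1$, on which $\psi$ has degree $2^k$. There $1-\psi$ is an equivalence. Thus $\fib(1-\psi)=\Sph\vee\Sigma^{-1}\Sph$ with trivial action, and this is its own Tate construction by Lin's theorem \cite{Lin}.

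By \cite[Lemma II.4.2]{NS}, $\can$ is the canonical map $\Sph^{h\T}\to\Sph^{t\T}$. Its fiber is $S^\sigma\wedge\Sigma^\infty_+B\T$, where the sign representation $\sigma$ is the Lie algebra of $\T$. Smashing with $S^\sigma$ does not change the Tate construction, and $(\Sigma^\infty_+B\T)^t\simeq\Sigma^\infty_+\RP^\infty$ by Appendix B.
\end{proof}

We need one auxiliary category. Let $\Sph_2$ be the $2$-complete sphere. For $R=\Sph_2$, $\Z_2$ or $\F_2$, let $\cU(R)$ be the category of perfect $R$-modules with an action of the cyclic group $\langle\zeta\rangle$ of order three, whose invariants are zero. We give it the $R$-linear duality, for which the adjoint of $\zeta$ is $\zeta^{-1}$. Since $3$ is invertible, $\cU(R)$ is the category of perfect modules over a factor $R[\zeta]$ of the group ring, with $\pi_0R[\zeta]$ equal to $W(\F_4)$ or $\F_4$.

\begin{Lemma}\label{U}
$\TC(\cU(\Sph_2))^t=0$.
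\end{Lemma}

\begin{proof}
The spectrum $H\F_2\wedge\THH(\cU(\Sph_2))$ is the Hochschild homology of $\F_4$ over $\F_2$, which is $\F_4$ in degree zero. The reflection sends the class of an endomorphism to that of its adjoint, and so exchanges the basis elements $\zeta$ and $\zeta^{-1}$. As a $V$-spectrum it is therefore induced from $\mu_2$, and Proposition \ref{criterion} applies.
\end{proof}

Let $\mathcal D$ be the full subcategory of stable categories with duality on $\cU(\Sph_2)$, on the perfect $\Sph_2$-modules, and on the perfect $\cC(X,\xi)$-modules for finite $X$.

\begin{Proposition}\label{lambda}
On $\mathcal D$, the transformation $\Xi:L^q\to K^t$ has an essentially unique natural lift $\lambda:L^q\to(\Ki)^t$.
\end{Proposition}

\begin{proof}
It suffices to show that $\mathrm{map}(L^q(\cC),\TC(\cC')^t)=0$ for all $\cC,\cC'$ in $\mathcal D$. The spectrum of natural transformations $L^q\to\TC^t$ is a limit of such mapping spectra.

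We have $\TC(\Sph_2)\simeq\TC(\Sph)$, since $\THH$ modulo $2$ is unaffected by completion. So by Theorem \ref{excision}, Proposition \ref{TCS} and Lemma \ref{U}, the spectrum $Y=\TC(\cC')^t$ is a finite extension of shifts of $2$-completed suspension spectra. Suspension spectra are harmonic \cite{HR}, while $H\F_2$ is acyclic for all Morava $K$-theories of finite height. Hence $\mathrm{map}(H\F_2,Y)=0$.

Since $Y$ is $2$-complete, $\mathrm{map}(H\Z,Y)=0$ also. So $Y$ receives no maps from any generalized Eilenberg--Mac Lane spectrum, and (F1) finishes the proof.
\end{proof}

Passing to cofibers defines $\nu:L^n(X,\xi)\to\TC(X,\xi)^t$, and the diagram of Theorem B.

\section{Arithmetic and low-dimensional checks}\label{checks}

\begin{Void}\label{checkU}
\textbf{The map $\lambda$ is an equivalence for $\cU(\Sph_2)$.}
\end{Void}

By (F1) and (F2), its source and target may be computed in $\cU(\F_2)$, that is, for $\F_4$ with its nontrivial involution. Hermitian forms over $\F_4$ are classified by rank, and have unique quadratic refinements. So the source has homotopy groups $\Z/2$ in even degrees, detected by the rank, and $0$ in odd degrees.

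The composite of $\lambda$ with the map to $(HK_0(\F_4))^t=(H\Z)^t$ is induced by $\Xi$, and records the rank modulo $2$. Hence $\lambda$ is injective on homotopy groups. The target is the Tate construction on $\Sigma^{-2}H\Z_2$. Whatever the action, its homotopy groups are $\Z/2$ in one parity and $0$ in the other. So $\lambda$ is bijective on homotopy groups.

\begin{Void}\label{checkS2}
\textbf{The map $\lambda$ is an equivalence for $\Sph_2$.}
\end{Void}

Forgetting the action of $\zeta$ is a duality-preserving functor from $\cU(\Sph_2)$ to perfect $\Sph_2$-modules. By naturality of $\lambda$, it is enough to show that this functor induces equivalences on $L^q$ and $\Ki$. Again we may work over $\F_2$.

The groups $L^q_i(\F_2)$ are $0$ for odd $i$, and $\Z/2$, detected by the Arf invariant, for even $i$. The generator for $\cU(\F_2)$ is a nondegenerate quadratic form on $\F_2^2$ invariant under $\zeta$. Since $\zeta$ permutes the three nonzero vectors, the form is anisotropic and has Arf invariant one. This settles $L^q$.

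On $\pi_0\TR$ the functor induces a map $W(\F_4)\to\Z_2$. It is surjective, because it lifts the trace $\F_4\to\F_2$ on $\pi_0\THH$. So the induced map $\Z_2\to\Z_2$ on cokernels of $1-F$ is surjective, hence bijective. By (F2) this settles $\Ki$.

\begin{Void}\label{checkS}
\textbf{The map $\lambda$ is a $2$-adic equivalence for $\Sph$.}
\end{Void}

Write $F(R,R')$ for the fiber of $F(R)\to F(R')$. By (\ref{checkS2}), it suffices to treat $\lambda:L^q(\Sph,\Sph_2)\to\Ki(\Sph,\Sph_2)^t$. As $\TC(\Sph,\Sph_2)=0$, this is the left-hand vertical map in
\[
\begin{array}{ccccc}
L^q(\Sph,\Sph_2)&\longrightarrow&L^q(\Z,\Z_2)&\longrightarrow&L^q(\Z[1/2],\Q_2)\\
\ \downarrow^{\Xi}&&\ \downarrow^{\Xi}&&\ \downarrow^{\Xi}\\
K(\Sph,\Sph_2)^t&\longrightarrow&K(\Z,\Z_2)^t&\longrightarrow&K(\Z[1/2],\Q_2)^t.
\end{array}
\]
The horizontal maps on the left are equivalences, by (F1), (F2) and the vanishing of $\TC(\Z,\Z_2)$. Those on the right are equivalences by the localization sequences for inverting $2$, since $\Z$ and $\Z_2$ have the same perfect $2$-torsion modules (for $L$-theory see \cite[\S4.4]{C2}). The right-hand vertical map is a $2$-adic equivalence by (F4).

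\begin{Void}\label{arf}
\textbf{The Arf class in $L^q_{-2}(*)=\Z/2$ maps to zero in $L^v_{-2}(*)$.}
\end{Void}

Let $P$ be the dual of a finite spectrum. A quadratic form of dimension $i$ on that spectrum is an element of $\pi_i(P\wedge P)_{hC_2}$. A visible form is an element of $\pi_i(P\wedge P)^{C_2}$, where for this paragraph $P\wedge P$ is the genuine equivariant smash square. The two are related by the isotropy separation sequence
\[
(P\wedge P)_{hC_2}\longrightarrow(P\wedge P)^{C_2}\longrightarrow P .
\]

Take $P=\Sigma^{-1}\Sph$, so that $P\wedge P=S^{-1-\sigma}$. We claim that the boundary map
\[
\Z=\pi_{-1}P\longrightarrow\pi_{-2}(P\wedge P)_{hC_2}=\Z/2
\]
is onto. Otherwise there is a stable equivariant map $S^\sigma\to S^0$ of degree one on fixed points. Its restriction to $S^0$ has underlying degree zero and degree one on fixed points. This is impossible, since the two degrees of an element of the Burnside ring of $C_2$ have the same parity. Hence the quadratic form $1\in\Z/2$ becomes zero as a visible form.

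For $P=\Sigma^{-1}\Sph\vee\Sigma^{-1}\Sph$, the group of quadratic forms of dimension $-2$ is $\Z/2\oplus\Z\oplus\Z/2$. The Arf form is $(1,1,1)$ and the hyperbolic form is $(0,1,0)$. By the claim they define the same visible form.

\begin{Void}\label{checknu}
\textbf{The map $\nu:L^n(*)\to\TC(\Sph)^t$ is a $2$-adic equivalence.}
\end{Void}

We use cohomology with coefficients $\F_2$. By (F3) and Proposition \ref{TCS}, both spectra have no homotopy below degree $-1$, and
\[
\dim H^i(\TC(\Sph)^t)\leq\dim H^i(L^n(*))<\infty
\]
for all $i$. So it suffices to show that $\nu^*$ is surjective.

By (\ref{arf}), some $\alpha\in L^n_{-1}(*)$ has boundary the Arf class. By (\ref{checkS}), the boundary of $\nu(\alpha)$ is the nonzero element of $\pi_{-2}(\Ki(\Sph)^t)=\Z/2$. Hence $\nu(\alpha)$ is not divisible by $2$, and by the Hurewicz theorem it is nonzero in mod $2$ homology. The image of $\nu^*$ therefore contains the generator $x^{-1}$ of $H^{-1}(\RP^\infty_{-1})$. Since $\mathrm{Sq}^i x^{-1}=x^{i-1}$ for all $i\geq0$, it contains all of $H^*(\RP^\infty_{-1})$.

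That subspace has codimension one in $H^*(L^n(*))$. Being generated in degree $-1$, it restricts to zero along the unit $\Sph\to L^n(*)$. On the other hand, the composite
\[
\Sph\longrightarrow L^n(*)\overset{\nu}{\longrightarrow}\TC(\Sph)^t\longrightarrow\THH(\Sph)^t=\Sph^t
\]
is the canonical map (Appendix A), which is a $2$-adic equivalence by Lin's theorem. So the image of $\nu^*$ also contains a class that is nonzero on the unit, and $\nu^*$ is onto.

\section{The equivalences for Theorems A and B}\label{proofs}

\begin{Void}
\textbf{Proof of Theorem B.}
\end{Void}

The source and target of $\nu$ are excisive, by (F3) and Theorem \ref{excision}. So (\ref{checknu}) shows that $\nu$ is a $2$-adic equivalence for every finite complex.

Let $\Delta(X,\xi)$ be the cofiber of $\Xi$ modulo $2$. It is now also the cofiber of $\lambda$ modulo $2$. For connected $X$, the category $\cC(X,\xi)$ is equivalent to the connective ring spectrum $\Sph[\Omega X]$, whose $\pi_0$ is $\Z[\pi_1X]$. By (F1) and (F2), a map of connected pairs that is an isomorphism on $\pi_1$ therefore induces an equivalence on $\Delta$.

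Suppose that $(X,\xi)$ and $(X',\xi')$ have the same $(\pi,w)$. Attach finitely many $2$-cells to $X\vee X'$ so as to identify the two copies of a finite generating set of $\pi$. The fibration $\xi\vee\xi'$ is orientable, and hence trivial, on each attaching circle. So it extends to the resulting complex $X''$. Both $X\to X''$ and $X'\to X''$ are isomorphisms on $\pi_1$, whence $\Delta(X,\xi)\simeq\Delta(X',\xi')$.\hfill$\Box$

\begin{Void}\label{proofA}
\textbf{Proof of Theorem A.}
\end{Void}

Since (\ref{square}) is cartesian, it suffices to treat $\Xi$, and we may take $\xi$ of rank zero. By Theorem B we may further take $X=B\pi$, with $\xi$ the reduced line bundle of $w$. We must show that $\lambda$ is a $2$-adic equivalence. It is one for each point of $X$, by (\ref{checkS}). So it remains to show that the assembly maps for $L^q$ and $(\Ki)^t$ are equivalences at $(X,\xi)$.

For $L^q$ this is admissibility, together with (F1). For $\Ki$, (F2) allows us to replace $\cC(X,\xi)$ by $H\Z\wedge\cC(X,\xi)$, naturally and equivariantly. Now consider the cofiber sequence
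\[
\Ki(H\Z\wedge\cC(X,\xi))^t\to K(H\Z\wedge\cC(X,\xi))^t\to\TC(H\Z\wedge\cC(X,\xi))^t .
\]
Assembly for the middle term is the Tate construction on the assembly map of $K(\Z\pi)$, which is an equivalence by admissibility. Assembly for the right-hand term is an equivalence by Theorem \ref{excision}. Hence the same holds for the left-hand term.\hfill$\Box$

\begin{Remarks}
\textbf{1.} The hypothesis on $L$-theory is necessary modulo $2$. Suppose that $B\pi$ is finite and that assembly for $K(\Z\pi)$ is an equivalence. Then (\ref{proofA}) shows that the conclusion of Theorem A is \emph{equivalent} to assembly for $L^q(\Z\pi,w)$ being a $2$-adic equivalence. For groups with torsion we have proved only the reduction in Theorem B.

\textbf{2.} Finiteness of $X$ cannot simply be omitted: $\Xi$ is not a $2$-adic equivalence for $X=\RP^\infty$ with trivial $\xi$. The trace to $\Sigma^\infty_+LX$, followed by evaluation at a point fixed by $r$, makes $\Sigma^\infty_+X$ an equivariant retract of $A(X)$. Since $L^v$ commutes with filtered colimits, Lin's theorem for the finite subcomplexes shows that $L^v(X)/2\to(\Sigma^\infty_+X)^t/2$ factors through $\Sigma^\infty_+X/2$. Its image on $\pi_0$ thus has order at most $2$. But by the Segal conjecture in the form of \cite{LMM}, $(\Sigma^\infty_+X)^t$ is the completion of $\Sigma^\infty_+(X\sqcup X)$, so the target group has order $4$.
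\end{Remarks}

\section{Computations and manifolds}\label{computations}

\begin{Void}
\textbf{Proof of Theorem C.}
\end{Void}

By (F3), $\Str(X,\xi)$ is also the cofiber of assembly for $L^v$. Theorem A, for $X$ and for its points, therefore shows that
\[
\Xi:\Str(X,\xi)\longrightarrow\Wh(X,\xi)^t
\]
is a $2$-adic equivalence. The target is $2$-complete. By admissibility, the homotopy groups of the source are, up to the shift by the rank of $\xi$, the relative groups $H_i(B\pi,X;L^q(\Z)^w)$. These are finitely generated, and the first assertion follows.

The algebraic surgery sequence \cite[\S\S18, 25]{Ran} gives homomorphisms
\[
\pi_k\widetilde{\mathcal S}(M)\longrightarrow\pi_{k+1}\Str(M,\nu_M)
\]
which are injective for $k=0$ and bijective for $k\geq1$. This proves (a) and (b). Finally, the pull-back of (\ref{WW}) maps by a $2$-adic equivalence to $\Wh(M,\nu_M)^{hC_2}$. So (c) follows from the theorem of Weiss and Williams recalled in Section \ref{background}.\hfill$\Box$

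\medskip

For example, if $n\geq2$ and $\xi$ is trivial, then $\Str(S^n)=\Sigma^{n+1}L^q(\Z)$, and we obtain
\[
\Wh(S^n)^{tC_2}\simeq\Sigma^{n+1}L^q(\Z)^\wedge_2 .
\]
Thus the signature and the Kervaire invariant can both be recovered from the involution on the pseudoisotopy spectrum of a single sphere.

For a point, the square of \cite[Theorem A]{BK} has the following counterpart. Here $\GW(\Sph)=\GW(*)$, and $\GW^s(\Z)$ is the homotopy symmetric Hermitian $K$-theory of \cite{C3}.

\begin{Corollary}
The square
\[
\begin{array}{ccc}
\GW(\Sph)&\longrightarrow&\TC(\Sph)^{hC_2}\\
\downarrow&&\downarrow\\
\GW^s(\Z)&\longrightarrow&\TC(\Z)^{hC_2}
\end{array}
\]
is homotopy cartesian after $2$-completion. The groups $\pi_i(K(\Sph)^{tC_2})$ are $\Z_2\oplus\Z_2$ for $i=0$, and zero for $i=-1,-2$. For $i\leq-3$ they are:
\[
\begin{array}{c|cccc}
i\ (\mathrm{mod}\ 4)&0&1&2&3\\ \hline
\pi_i(K(\Sph)^{tC_2})&\Z_2&0&\Z/2&0
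\end{array}
\]
\end{Corollary}

\begin{proof}
By Theorem A and \cite[\S3.1]{C3}, the left-hand column is $2$-adically $K(\Sph)^{hC_2}\to K(\Z)^{hC_2}$. So the first assertion follows from (F2).

For the second, we compute $L^v_i(*)$. By (F3), $L^n_i(*)$ is finite for $i>0$, is $\Z$ for $i=0$, is $\Z/2$ for $i=-1$, and vanishes for $i<-1$. The boundary $L^n_{-1}(*)\to L^q_{-2}(\Z)$ is bijective by (\ref{arf}). The long exact sequence now gives the groups, and Theorem A tensors them with $\Z_2$.
\end{proof}

\bigskip
\begin{center}
\textsc{Appendix A: on involutions}
\end{center}
\smallskip

We record the facts about the involution on $\TC$ that were used above. For rings, much finer equivariant structure is constructed in \cite{Hog} and \cite{DMP}.

\smallskip

\textbf{Dualities.} Passage to the opposite category is a strict involution on categories enriched in orthogonal spectra. It preserves cofibrant objects and Dwyer--Kan equivalences, and so defines a $C_2$-action on the $\infty$-category of spectral categories. A \emph{category with duality} is a homotopy fixed point of this action. The same definition applies to categories enriched in spaces or in $H\F_2$-modules.

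The idempotent complete stable $\infty$-categories form an invariant reflective subcategory, the reflection being the formation of perfect modules. The induced action on it is the usual one, since taking underlying $\infty$-categories commutes with taking opposites. Thus an idempotent complete Poincar\'e $\infty$-category has an underlying category with duality \cite[\S7.2]{C1}.

The category of finite spectra, together with the object $\Sph$, is initial among stable categories with a chosen object. So it has a unique duality for which $\Sph$ is a homotopy fixed point. The duality of the visible structure on a point therefore agrees with the one induced by the commutative ring $\Sph$.

\smallskip

\textbf{The cyclic bar construction.} Reading a cyclic string of morphisms backwards gives a natural isomorphism $\THH(\cC^{\mathrm{op}})\cong\THH(\cC)$. It has square one, and carries the action of $z\in\T$ to that of $z^{-1}$. The cyclotomic structure is given by the diagonal maps, which duplicate a string \cite{ABG}, and these commute with reversal.

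Hence $\THH$ is an equivariant functor to cyclotomic spectra, where $C_2$ acts on the target by inverting $\T$. On homotopy fixed points, it sends a category with duality to a cyclotomic spectrum with involution. Reversal is defined in the same way for the other two enrichments. It commutes with $\Sigma^\infty_+$, with base change to $H\F_2$, and with the isomorphism $\THH(R\wedge\cC)\cong\THH(R)\wedge\THH(\cC)$.

\smallskip

\textbf{The trace.} The group $C_2$ acts on functors from idempotent complete stable categories to spectra, by precomposition. We have just made $\TC$ a homotopy fixed point of this action. Let $\iota\cC$ be the space of objects of $\cC$. The functor $K$ is the initial additive functor under $\Sigma^\infty_+\iota$ \cite{BGT}, \cite{HLS}, and its involution is the one induced from $\iota$. Since $\iota$ is corepresented by finite spectra, there are equivariant equivalences
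\[
\mathrm{Map}(K,\TC)\simeq\mathrm{Map}(\Sigma^\infty_+\iota,\TC)\simeq\Omega^\infty\TC(\Sph).
\]
The cyclotomic trace corresponds to the unit of $\TC(\Sph)$ \cite[\S10]{BGT}. The unit is a homotopy fixed point, being the identity map of the cyclotomic sphere. This makes the trace equivariant, naturally in the category with duality. By construction, it carries the homotopy fixed point $[\Sph]$ of $K(\Sph)$ to the unit.

\bigskip
\begin{center}
\textsc{Appendix B: on complex conjugation}
\end{center}
\smallskip

We show that the composite
\[
\Sigma^\infty_+B\mu_2\longrightarrow(\Sigma^\infty_+B\mu_2)^t\longrightarrow(\Sigma^\infty_+B\T)^t
\]
is a $2$-adic equivalence. This is a case of the Segal conjecture, and the method is that of Lin \cite{Lin} and of Adams, Gunawardena and Miller \cite{AGM}.

The target is the limit of the Thom spectra $\Sigma BO(2)^{-k\det}$ as $k\to\infty$. The colimit of their mod $2$ cohomologies is
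\[
N=\Sigma\,\F_2[w_1^{\pm1},w_2].
\]
There is a natural, strongly convergent inverse limit of Adams spectral sequences, from $\mathrm{Ext}_{\mathcal A}(N,\F_2)$ to the $2$-completed homotopy of the limit \cite[\S2]{LNR}. Here $\mathcal A$ is the Steenrod algebra. So it suffices to show that the induced map $N\to H^*(B\mu_2)=\F_2[y]$ is an isomorphism on $\mathrm{Ext}$.

This map restricts along $BV\to BO(2)$, by $w_1\mapsto x$ and $w_2\mapsto xy+y^2$, and then takes the coefficient of $x^{-1}$. Now
\[
(xy+y^2)^j=\sum_i x^{j-i}\,\mathrm{Sq}^i(y^j).
\]
So restriction identifies $N$ with the suspension of the $\F_2[x^{\pm1}]$-span of the total squares in $\F_2[x^{\pm1},y]$. That is the Singer construction on $\F_2[y]$, and the coefficient of $x^{-1}$ is its evaluation map. The evaluation map induces an isomorphism on $\mathrm{Ext}_{\mathcal A}(-,\F_2)$ by \cite{AGM}; see also \cite[\S3]{LNR}.\hfill$\Box$

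\end{document}
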